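\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Lee--Yang zeros and deterministic counting for the random cluster model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the cluster weights $q\ge1$ for which the Lee--Yang zeros of the random cluster model avoid the positive field axis, uniformly over all graphs and all temperatures: this happens if and only if $q\le2$. For $1<q<2$, where no such result was known to us, we exhibit a zero-free sector whose angle depends on $q$ alone. It follows that the free energy is analytic at every positive field. We also obtain a deterministic polynomial-time approximation scheme for the partition function at any temperature and any positive field, on graphs of arbitrary degree.
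\end{abstract}

\maketitle

\section{Introduction}

The random cluster model of Fortuin and Kasteleyn \cite{FK72} is a distribution on subgraphs in which every connected component has weight $q$. It contains bond percolation ($q=1$), the Ising model ($q=2$) and the Potts models (larger integers $q$), and its partition function is a version of the Tutte polynomial.

The complex zeros of a partition function govern both its phase transitions and its approximability. For $q=2$, Lee and Yang \cite{LY52} proved that there are no zeros when the external field has positive real part. Their theorem holds on every graph and at every temperature. It rules out phase transitions in a positive field, and Liu, Sinclair, and Srivastava \cite{LSS19} turned it into a deterministic counting algorithm for bounded degree graphs, using the interpolation method \cite{Bar16,PR17}. For $q>2$ one should not expect an analogue, since the mean-field transition is of first order \cite{BGJ96}.

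The interval $1<q<2$ is harder to approach. The mean-field transition is continuous there \cite{BGJ96}, which suggests that the model behaves like the Ising model. However, there is no spin representation, and the standard proofs of the Lee--Yang theorem, including the contraction method of Asano and Ruelle \cite{Asa70,Rue71}, need one. The zeros have been located for one-dimensional chains \cite{GU94}. For the model in a field, see also \cite{BBCK00,HK23}. We know of no earlier zero-free region, for any $q\in(1,2)$, that covers all positive fields on all graphs.

In this paper we provide such a region. A related work is that of Feng, Guo, and Yang \cite{FGY26} on ferromagnetic two-spin systems. Pinning a spin can move those systems out of their zero-free regime. They therefore pass to equivalent edge models, among them a random cluster type model in which each component has a weight with two terms, and they only ever pin edges. To prove stability, they combine Asano contraction with a recursion on pendant trees, along which the complex fields stay in a tube whose radius is the real potential function of Guo and Lu \cite{GL18}. We also use a tube, for a model that has no spins. Here the tube has to absorb cycles as well as trees, because Asano contraction is not available.

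\subsection{Zeros and counting for the random cluster model}

Let $G=(V,E)$ be a finite simple graph with $n$ vertices and $m$ edges. Each edge has a coupling $J_e\ge0$ and a weight $w_e=e^{J_e}-1$. We put $J_{xy}=0$ for non-edges. Write $\theta=q-1$. For $z\in\mathbb C^V$, the partition function is
\begin{equation}\label{eq:Z}
 Z_G(z)=\sum_{\omega\subseteq E}w^\omega\prod_{C\in\kappa(\omega)}\bigl(1+\theta z^C\bigr),
\end{equation}
where $\kappa(\omega)$ is the set of vertex sets of the components (clusters) of $(V,\omega)$, $w^\omega=\prod_{e\in\omega}w_e$, and $z^C=\prod_{v\in C}z_v$. The external field at $v$ is $h_v$, where $z_v=e^{-h_v}$. At $z=\one$, every cluster has weight $q$. For an integer $q$, \eqref{eq:Z} is the partition function of the ferromagnetic Potts model in which one colour has weight $1$ at $v$ and the other colours have weight $z_v$.

Our main result is the following.

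\begin{theorem}\label{thm:sector}
Let $1\le q<2$ and $\alpha=q(2-q)/15$. For every graph $G$ and all couplings $J_e\ge0$, we have $Z_G\bigl((e^{-\zeta_v})_{v\in V}\bigr)\ne0$ whenever each $\zeta_v\in\mathbb C$ is zero or satisfies $|\arg\zeta_v|\le\arcsin\alpha$.
\end{theorem}

The case $q=1$ is trivial, and $q=2$ is covered by the Lee--Yang theorem. The range $q\le 2$ cannot be enlarged, even for trees with a uniform field. Let $T_k$ be the complete ternary tree of depth $k$.

\begin{theorem}\label{thm:converse}
For every $q>2$ and $\eps>0$, there are an edge weight $w>0$ and a field $h_*\in(0,\eps)$ with the following property. Every open disk centred at $h_*$ contains a zero of $\zeta\mapsto Z_{T_k}(e^{-\zeta}\one)$ for all sufficiently large $k$.
\end{theorem}

Thus a graph-independent neighbourhood of the positive field axis is free of zeros if and only if $q\le2$. In particular, the model has no thermodynamic phase transition in a positive field when $q\le 2$.

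\begin{corollary}\label{cor:analytic}
Let $1\le q\le2$. Let $(G_i)$ be any sequence of graphs with non-negative couplings such that
\[
 f(h)=\lim_{i\to\infty}\frac1{|V(G_i)|}\log\frac{Z_{G_i}(e^{-h}\one)}{Z_{G_i}(0)}
\]
exists for all $h>0$, for example growing boxes in $\mathbb Z^d$ with a uniform coupling. Then $f$ is real analytic on $(0,\infty)$.
\end{corollary}

We also obtain a fully polynomial-time approximation scheme (FPTAS).

\begin{theorem}\label{thm:fptas}
Fix rationals $1\le q<2$, $w>0$ and $0<\lambda<1$. There is a deterministic algorithm that, given any graph $G$ and $\eps\in(0,1)$, approximates $Z_G(\lambda\one)$ with uniform edge weight $w$ within a factor $e^{\pm\eps}$. Its running time is $(n/\eps)^{O(1)}$, where the exponent depends only on $q,w,\lambda$.
\end{theorem}

No bound on the degree or on the temperature is needed. For comparison, at zero field there is a randomised approximation scheme for $q=2$ \cite{JS93}, and the problem is \#BIS-hard for $q>2$ \cite{GJ12}. The algorithm of Liu and Yin \cite{LiuY26} handles every $q\ge1$, but it is randomised and takes time $\exp(\widetilde O(m^{1/3}))$ at fixed accuracy. Deterministic counting without a degree bound has recently been studied in \cite{LiY26,YZ26}. We are not aware of an earlier FPTAS for any $q\in(1,2)$ that works at all temperatures and all positive fields, even on bounded degree graphs.

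Our results have two limitations. First, Theorem~\ref{thm:sector} gives a sector and not the whole half-plane $\re\zeta>0$, and the sector shrinks as $q\to2$. We do not know whether the half-plane is zero-free for $1<q<2$. Second, Theorem~\ref{thm:fptas} does not cover zero field.

\subsection{The rooted model}

Think of the two terms of $1+\theta z^C$ as two colours for the cluster $C$, \emph{blue} and \emph{red}. This colouring goes back to \cite{BGJ96,CM98}. Attach a new vertex, the \emph{root}, to each $x\in V$ with coupling $\eta_x\ge0$, and write $\eta(C)=\sum_{x\in C}\eta_x$. A cluster $C$ of $G$ joins the root with total weight $e^{\eta(C)}-1$. If it does, we give it a further factor $1$ when the root is blue, and $z^C$ when the root is red. This leads to the two \emph{rooted partition functions}
\begin{align}
 \cB_G(\eta,z)&=\sum_{\omega\subseteq E}w^\omega\prod_{C\in\kappa(\omega)}\bigl(e^{\eta(C)}+\theta z^C\bigr),\label{eq:B}\\
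 \cR_G(\eta,z)&=\sum_{\omega\subseteq E}w^\omega\prod_{C\in\kappa(\omega)}\bigl(1+(e^{\eta(C)}+\theta-1)z^C\bigr),\label{eq:R}
\end{align}
and to their ratio $R_G(\eta,z)=\cR_G(\eta,z)/\cB_G(\eta,z)$. Both functions equal $1$ on the empty graph.

\begin{remark}[Comparison with two-spin systems]
The model of \cite{FGY26} gives a component the weight $\lambda^{|V(C)|}(\beta-1)^{|E(C)|}+(\gamma-1)^{|E(C)|}$. On a forest, \eqref{eq:Z} with uniform parameters can be written in this form, because $|V(C)|-|E(C)|=1$. This is the rank-two approximation of Bencs, Borb\'enyi, and Csikv\'ari \cite{BBC23}. On graphs with cycles the two models differ, since in \eqref{eq:Z} the factor $\theta$ is paid once per red cluster, however many cycles it has.
\end{remark}

\section{Proof outline of the zero-free region}

From now on we assume $0<\theta<1$, except in Sections~\ref{sec:converse} and~\ref{sec:analytic}. We put
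\[
 \alpha=\frac{1-\theta^2}{15}=\frac{q(2-q)}{15}.
\]

\subsection{Tubes with a moving reference}

A common way to prove zero-freeness is to show that a complex recursion stays close to a real one \cite{PR19,SS21}. In \cite{FGY26}, the permitted distance from a real value $r$ is essentially a small multiple of $r\log(r^\circ/r)$, for a constant $r^\circ$. A constant $r^\circ$ is too crude on graphs with cycles. There, a ratio can be small just because its vertex is tied to the root through another path, and this does not make it sensitive to the field. Our radius has a similar form, with $r^\circ$ computed on the same instance as $r$, but at a weaker real field.

\begin{definition}\label{def:adm}
A triple $(r,r^\circ,\tilde r)\in\mathbb R\times\mathbb R\times\mathbb C$ is \emph{admissible} if $0<r\le r^\circ\le1$ and
\[
 |\tilde r-r|\le\hat r-r,\qquad\text{where }\hat r=r^{1-\alpha}(r^\circ)^\alpha.
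\]
\end{definition}

For small $\alpha$, the radius $\hat r-r$ is close to $\alpha r\log(r^\circ/r)$. The triple $(c,c,c)$ is admissible for $0<c\le1$. Coordinatewise products of admissible triples are admissible, because
\[
 |\tilde r\tilde s-rs|\le(r+|\tilde r-r|)(s+|\tilde s-s|)-rs\le\hat r\hat s-rs.
\]

\begin{theorem}\label{thm:stability}
Let $G$ be a graph with non-negative couplings, and let $\eta\in\mathbb R_{\ge0}^V$. Suppose that $(z_v,z_v^\circ,\tilde z_v)$ is admissible for every $v\in V$. Then $\cB_G(\eta,\tilde z)\ne0$, and the triple
\[
 \bigl(R_G(\eta,z),\,R_G(\eta,z^\circ),\,R_G(\eta,\tilde z)\bigr)
\]
is admissible.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sector}]
If $\zeta_v=0$, put $h_v=0$. Otherwise put $h_v=|\zeta_v|/\cos(\arg\zeta_v)$, so that $|\zeta_v-h_v|=h_v|\sin(\arg\zeta_v)|\le\alpha h_v$. In both cases $|e^{-\zeta_v}-e^{-h_v}|\le e^{-h_v}(e^{\alpha h_v}-1)$, so $(e^{-h_v},1,e^{-\zeta_v})$ is admissible. Apply Theorem~\ref{thm:stability} with $\eta=0$, where $\cB_G=Z_G$.
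\end{proof}

\subsection{Stability via a comparison of the two colours}

We prove Theorem~\ref{thm:stability} by raising the root couplings from $0$, one at a time. For $t\in V$, let
\begin{equation}\label{eq:ab}
 b_t=\partial_{\eta_t}\log\cB_G,\qquad a_t=\partial_{\eta_t}\log\cR_G.
\end{equation}
As $\eta_t$ grows, the ratio $R_G$ satisfies a linear differential equation whose coefficients are given by ratios on $G-t$. The induction hypothesis controls these coefficients. It then remains to check that the radius of the tube is a supersolution of the equation for the error.

This check rests on the following statement about real fields. It says that $a_t$ responds to the field more strongly than $b_t$ does, by a factor of at least $1/\theta$.

\begin{lemma}\label{lem:secant}
Let $\eta\ge0$ and $0<z_v\le z^\circ_v\le1$ for all $v$. Fix $t\in V$. Let $a,b$ be the values of $a_t,b_t$ at $(\eta,z)$, and let $a^\circ,b^\circ$ be their values at $(\eta,z^\circ)$. Then
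\begin{equation}\label{eq:secant}
 0<a\le a^\circ\le b^\circ\le b\le2b^\circ,\qquad b-b^\circ\le\theta\,(a^\circ-a).
\end{equation}
\end{lemma}

The strict inequality $\theta<1$ gives a second-order gain, which pays for the second-order losses caused by complex coefficients. The next lemma records the required estimate. Its proof is deferred to Section~\ref{sec:numeric}.

\begin{lemma}\label{lem:numeric}
Suppose that $a,a^\circ,b,b^\circ$ satisfy \eqref{eq:secant}. Put $\hat a=a^{1-\alpha}(a^\circ)^\alpha$, $\tau=(b/b^\circ)^\alpha-1$, and $d=\tau/(1-\tau)$. Then $0\le\tau\le\alpha$, and
\[
 (1+\tau)(1+d+\tau d)\,\hat a-(1+2d)\,a+d\,b\le\alpha\bigl[(b-b^\circ)+(a^\circ-a)\bigr].
\]
\end{lemma}

We prove Lemma~\ref{lem:secant} in Section~\ref{sec:comparison} and Theorem~\ref{thm:stability} in Section~\ref{sec:stability}.

\section{Equivalent formulations}

This section collects the identities relating $Z$, $\cB$ and $\cR$. For $t\in V$, let $J_t=(J_{tx})_{x\ne t}$. A vector indexed by $V$ is restricted to $V\setminus\{t\}$ when it is used on $G-t$. We write $ze^{-\eta}$ for $(z_ve^{-\eta_v})_{v}$.

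\begin{lemma}\label{lem:id}
The following hold for all real $\eta$, complex $z$, and $t\in V$.
\begin{enumerate}
\item[(i)] $\cB_G(0,z)=\cR_G(0,z)=Z_G(z)$, $\;\cB_G(\eta,\one)=\cR_G(\eta,\one)$, and $\cB_G(\eta,z)=e^{\eta(V)}Z_G(ze^{-\eta})$.
\item[(ii)] $\cB_G$ and $\cR_G$ are affine functions of $e^{\eta_t}$, and
\[
 \partial_{\eta_t}\cB_G=e^{\eta_t}\,\cB_{G-t}(\eta+J_t,z),\qquad
 \partial_{\eta_t}\cR_G=e^{\eta_t}z_t\,\cR_{G-t}(\eta+J_t,z).
\]
\item[(iii)] $Z_G(z)=\cB_{G-t}(J_t,z)+\theta z_t\,\cR_{G-t}(J_t,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) and the affine dependence in (ii) can be read off from \eqref{eq:B} and \eqref{eq:R}.

For the rest, suppose that the cluster $D$ containing $t$ has a product weight $u^D$, and that every other cluster $C$ has weight $\Omega(C)$. Fix a configuration $\omega$ on $G-t$, and sum over the edges at $t$. The result is
\[
 w^\omega\,u_t\prod_{C\in\kappa(\omega)}\Bigl(\Omega(C)+\bigl(e^{J_t(C)}-1\bigr)u^C\Bigr).
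\]
For $\partial_{\eta_t}\cB_G$, take $u_x=e^{\eta_x}$ and $\Omega(C)=e^{\eta(C)}+\theta z^C$. For $\partial_{\eta_t}\cR_G$, take $u_x=e^{\eta_x}z_x$ and $\Omega(C)=1+(e^{\eta(C)}+\theta-1)z^C$. This proves (ii). For (iii), take $\Omega(C)=1+\theta z^C$, once with $u=\one$ and once with $u=z$.
\end{proof}

Define
\begin{equation}\label{eq:Q}
 Q_t(\eta,z)=z_te^{-\eta_t}\,R_{G-t}(J_t,ze^{-\eta}).
\end{equation}
By (i), we have $\cB_{G-t}(\eta+J_t,z)=e^{\eta(V\setminus\{t\})}\cB_{G-t}(J_t,ze^{-\eta})$. Together with (i)--(iii), this gives
\begin{equation}\label{eq:bQ}
 \cB_G(\eta,z)=e^{\eta(V)}\,\cB_{G-t}(J_t,ze^{-\eta})\,(1+\theta Q_t),\qquad b_t=\frac1{1+\theta Q_t},
\end{equation}
whenever the denominators are non-zero. If $\eta\ge0$ and $z\in(0,1]^V$, then comparing \eqref{eq:B} and \eqref{eq:R} factor by factor shows that $0<\cR_G\le\cB_G$. In that case $0<Q_t\le1$ and $\frac12\le b_t\le1$.

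\section{Comparing the two colours}\label{sec:comparison}

In this section $z_v=e^{-h_v}$ with real $h_v\ge0$, and $\eta\ge0$. For $x,y\in V$, not necessarily distinct, define
\[
 \chi_{xy}=\partial_{\eta_x}\partial_{\eta_y}\log\cB_G,
\]
\[
 X_{xy}=\partial_{\eta_x}\partial_{\eta_y}\log\cR_G,\qquad
 Y_{xy}=-\partial_{\eta_x}\partial_{h_y}\log\cR_G,\qquad
 W_{xy}=\partial_{h_x}\partial_{h_y}\log\cR_G.
\]
By Lemma~\ref{lem:id}(i), $\chi_{xy}$ depends on $(\eta,h)$ only through $\eta+h$, and either of its two derivatives may be taken in $h$ instead. In particular,
\begin{equation}\label{eq:dh}
 \partial_{h_y}b_x=\chi_{xy},\qquad\partial_{h_y}a_x=-Y_{xy}.
\end{equation}

\begin{lemma}\label{lem:compare}
For every graph, all $\eta,h\ge0$ and all $x,y\in V$, we have $\chi_{xy}\ge0$ and
\begin{equation}\label{eq:compare}
 X_{xy}\ge\chi_{xy},\qquad\theta\,Y_{xy}\ge\chi_{xy},\qquad W_{xy}\ge\chi_{xy}.
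\end{equation}
\end{lemma}

Only the middle inequality is used later, but the induction needs all three. Step~2 of the proof is an inequality of Griffiths--Hurst--Sherman type \cite{GHS70}. We first deduce Lemma~\ref{lem:secant}.

\begin{proof}[Proof of Lemma~\ref{lem:secant}]
By \eqref{eq:dh} and Lemma~\ref{lem:compare}, $0\le\partial_{h_y}b_t\le-\theta\,\partial_{h_y}a_t$ for every $y$. Integrating between the two fields gives $0\le b-b^\circ\le\theta(a^\circ-a)$. At $h=0$ we have $a_t=b_t$ by Lemma~\ref{lem:id}(i), so integrating from $h=0$ gives $a^\circ\le b^\circ$. Finally, $a>0$ by Lemma~\ref{lem:id}(ii), and $b\le1\le2b^\circ$.
\end{proof}

We use one identity repeatedly. Let $F_0,F_1$ be positive smooth functions, let $w\ge0$ be a constant, and put $f=F_1/F_0$. For any two partial derivatives $D,D'$,
\begin{equation}\label{eq:mix}
 DD'\log(F_0+wF_1)=(1-\pi(f))\,DD'\log F_0+\pi(f)\,DD'\log F_1+c(f)\,(Df)(D'f),
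\end{equation}
where
\[
 \pi(f)=\frac{wf}{1+wf},\qquad c(f)=\frac{w}{f(1+wf)^2}.
\]
Note that $\pi$ is non-decreasing in $f$ and $c$ is non-increasing in $f$.

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
We use induction on $|V|$. There is nothing to prove for the empty graph.

\smallskip\noindent\emph{Step 1: the case $\eta=0$.}
Let $\mu(\omega)\propto w^\omega\prod_C(1+\theta z^C)$. Let $C_x$ be the cluster of $x$, and put $\varrho_x=z^{C_x}/(1+\theta z^{C_x})$. Define
\[
 K=\Cov_\mu(\varrho_x,\varrho_y),\qquad M_j=\Ex_\mu\bigl[\varrho_x^{\,j}\,\one\{C_x=C_y\}\bigr]\quad(j=1,2).
\]
Add a vertex $g$ and join it to each $v$ with edge probability $1-z_v$. Summing over the new edges gives a cluster $C$ the factor $(1-z^C)+qz^C=1+\theta z^C$. Hence $\mu$ is the marginal on $E$ of an ordinary random cluster measure with parameter $q\ge1$. Such a measure satisfies the FKG inequality: any two decreasing functions have non-negative covariance \cite[Theorem~3.8]{Gri06}. Since $\varrho_x$ and $\varrho_y$ are decreasing in $\omega$, we get $K\ge0$. Moreover $q\varrho_x\le1$, so $M_1\ge qM_2\ge 0$.

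For a sum $F=\sum_\omega w^\omega\prod_C\Omega_C$ of positive terms, we have
\[
 DD'\log F=\Cov\Bigl(\sum_CD\log\Omega_C,\ \sum_CD'\log\Omega_C\Bigr)+\Ex\sum_CDD'\log\Omega_C,
\]
under the associated measure. Apply this to \eqref{eq:R} at $\eta=0$. The first derivatives of $\log\Omega_{C_x}$ in $\eta_x$ and in $h_x$ are $\varrho_x$ and $-\theta\varrho_x$. The second derivatives of types $\eta\eta$, $\eta h$ and $hh$ are $\varrho_x(1-\varrho_x)$, $-\varrho_x(1-\theta\varrho_x)$ and $\theta\varrho_x(1-\theta\varrho_x)$. Since $\cB_G=\cR_G$ at $\eta=0$, we also have $\chi_{xy}=W_{xy}$. Therefore
\[
 \chi_{xy}=W_{xy}=\theta\,Y_{xy}=\theta^2K+\theta M_1-\theta^2M_2\ge0,\qquad X_{xy}=K+M_1-M_2.
\]
It follows that
\[
 X_{xy}-\chi_{xy}=(1-\theta)\,(qK+M_1-qM_2)\ge0.
\]
This proves \eqref{eq:compare} at $\eta=0$. It also proves $\chi_{xy}\ge0$ for every $\eta\ge0$, since $\chi_{xy}$ depends only on $\eta+h$.

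\smallskip\noindent\emph{Step 2: merging a vertex into a blue root decreases $\chi$.}
Fix $t\in V$. Define $\chi^t,X^t,Y^t,W^t$ in the same way as $\chi,X,Y,W$, but with $\partial_{\eta_t}\cB_G$ and $\partial_{\eta_t}\cR_G$ in place of $\cB_G$ and $\cR_G$. By Lemma~\ref{lem:id}(ii), their $(x,y)$ entries vanish if $t\in\{x,y\}$. The other entries are those of $G-t$ with root couplings $\eta+J_t$. Thus $\chi^t,X^t,Y^t,W^t$ satisfy \eqref{eq:compare} by induction. We claim that
\begin{equation}\label{eq:ghs}
 \chi_{xy}\ge\chi^t_{xy}.
\end{equation}
This is clear if $t\in\{x,y\}$. Otherwise, both sides depend only on $\eta+h$, so we may assume $\eta=0$. Apply \eqref{eq:mix} to the decomposition in Lemma~\ref{lem:id}(iii), with $w=\theta$, $f=Q_t$, $D=\partial_{h_x}$ and $D'=\partial_{h_y}$. We get
\[
 \chi_{xy}=(1-\pi)\,\chi^t_{xy}+\pi\,W^t_{xy}+c\,(\partial_{h_x}Q_t)(\partial_{h_y}Q_t)
\]
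with $0\le\pi\le1$ and $c\ge0$. By \eqref{eq:bQ} and \eqref{eq:dh}, every derivative $\partial_{h_v}Q_t$ is non-positive. So the last term is non-negative, and \eqref{eq:ghs} follows from $W^t_{xy}\ge\chi^t_{xy}$.

\smallskip\noindent\emph{Step 3: raising one root coupling.}
Suppose that, for some $\eta\ge0$, the inequalities \eqref{eq:compare} hold for all $h\ge0$. We show that they also hold when $\eta_t$ is increased by $s\ge0$. Together with Step~1, this proves the lemma.

At the current $\eta$, we have $\partial_{h_y}(b_t-a_t)=\chi_{ty}+Y_{ty}\ge0$ for all $h\geq 0$, and $a_t=b_t$ at $h=0$. Hence $a_t\le b_t$.

Let $w=e^s-1$. By Lemma~\ref{lem:id}(ii), increasing $\eta_t$ by $s$ replaces $F$ by $F+w\,\partial_{\eta_t}F$, for both $F=\cB_G$ and $F=\cR_G$. Use primes for the new values. Then \eqref{eq:mix} gives
\begin{align*}
 \chi'_{xy}&=(1-\pi(b_t))\,\chi_{xy}+\pi(b_t)\,\chi^t_{xy}+c(b_t)\,\chi_{tx}\chi_{ty},\\
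 X'_{xy}&=(1-\pi(a_t))\,X_{xy}+\pi(a_t)\,X^t_{xy}+c(a_t)\,X_{tx}X_{ty},\\
 Y'_{xy}&=(1-\pi(a_t))\,Y_{xy}+\pi(a_t)\,Y^t_{xy}+c(a_t)\,X_{tx}Y_{ty},\\
 W'_{xy}&=(1-\pi(a_t))\,W_{xy}+\pi(a_t)\,W^t_{xy}+c(a_t)\,Y_{tx}Y_{ty}.
\end{align*}
We have $Y\ge\theta Y\ge\chi\ge0$ entrywise. So each of $X'_{xy}$, $\theta Y'_{xy}$ and $W'_{xy}$ is at least
\[
 (1-\pi(a_t))\,\chi_{xy}+\pi(a_t)\,\chi^t_{xy}+c(a_t)\,\chi_{tx}\chi_{ty}.
\]
Since $a_t\le b_t$, we have $\pi(a_t)\le\pi(b_t)$ and $c(a_t)\ge c(b_t)$. By \eqref{eq:ghs}, the last display is therefore at least $\chi'_{xy}$.
\end{proof}

\section{Stability of the polynomial}\label{sec:stability}

We prove Theorem~\ref{thm:stability} by induction on $|V|$. For the empty graph, the triple is $(1,1,1)$. Now let $V\neq\emptyset$, and assume the theorem for all smaller graphs. A plain symbol denotes a value at $z$, a circle denotes the value at $z^\circ$, and a tilde denotes the value at $\tilde z$.

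\subsection{Non-vanishing}

Fix $\eta\ge0$ and $t\in V$, and drop the index $t$ from $a_t$, $b_t$ and $Q_t$. The triples $e^{-\eta_v}(z_v,z_v^\circ,\tilde z_v)$ are admissible. By the induction hypothesis, $\cB_{G-t}(J_t,\tilde ze^{-\eta})\ne0$. By \eqref{eq:Q}, the triple $(Q,Q^\circ,\tilde Q)$ is admissible.

Write $1+\theta\tilde Q=(1+\xi)/b$, so that $\xi=\theta b(\tilde Q-Q)$. Put $u=Q^\circ/Q$. By \eqref{eq:bQ}, we have $\theta bQ=1-b$ and $b/b^\circ=b+(1-b)u$. Admissibility and the concavity of $u\mapsto u^\alpha$ give
\[
 |\xi|\le(1-b)(u^\alpha-1)\le\bigl(b+(1-b)u\bigr)^\alpha-1=(b/b^\circ)^\alpha-1=\tau.
\]
By Lemmas~\ref{lem:secant} and~\ref{lem:numeric}, $\tau\le\alpha<1$. Hence $\cB_G(\eta,\tilde z)\ne0$ by \eqref{eq:bQ}, which is the first assertion of the theorem.

Moreover, $\tilde b=b/(1+\xi)$. Thus $|\tilde b|\le b/(1-\tau)$, and $\cos(\arg\tilde b)\ge\sqrt{1-\tau^2}\ge1-\tau^2$. With $d=\tau/(1-\tau)$, we obtain
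\begin{equation}\label{eq:btilde}
 |\tilde b-b|\le d\,b,\qquad|\tilde b|-\re\tilde b\le\tau d\,b.
\end{equation}

\subsection{Raising a coupling preserves admissibility}

Write $R=R_G(\eta,z)$. At $\eta=0$ the triple $(R,R^\circ,\tilde R)$ is $(1,1,1)$. So it suffices to show that admissibility is preserved when one coordinate $\eta_t$ increases and the others are fixed. A dot denotes $\partial_{\eta_t}$. By Lemma~\ref{lem:secant}, the derivative of $\log(R^\circ/R)$ is $(a^\circ-a)+(b-b^\circ)\ge0$. Hence $0<R\le R^\circ\le1$ throughout.

Let
\[
 R_1=z_t\,R_{G-t}(\eta+J_t,z).
\]
This does not depend on $\eta_t$, and $(R_1,R_1^\circ,\tilde R_1)$ is admissible by induction. Lemma~\ref{lem:id}(ii) gives $\dot\cR_G=R_1\dot\cB_G$, at each of the three fields. Therefore
\begin{equation}\label{eq:ode}
 \dot R=b\,(R_1-R),\qquad\dot{\tilde R}=\tilde b\,(\tilde R_1-\tilde R),\qquad \frac{R_1}{R}=\frac ab,\qquad\frac{R_1^\circ}{R^\circ}=\frac{a^\circ}{b^\circ}.
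\end{equation}
Let $N=R^{1-\alpha}(R^\circ)^\alpha$ and $N_1=R_1^{1-\alpha}(R_1^\circ)^\alpha$. The radii of the two tubes are $\Psi=N-R$ and $\Psi_1=N_1-R_1$. The errors are $\mathcal E=\tilde R-R$ and $\mathcal E_1=\tilde R_1-R_1$, and $|\mathcal E_1|\le\Psi_1$. Subtracting the first two equations in \eqref{eq:ode} gives
\begin{equation}\label{eq:error}
 \dot{\mathcal E}+\tilde b\,\mathcal E=\tilde b\,\mathcal E_1-(\tilde b-b)(R-R_1).
\end{equation}

\begin{lemma}\label{lem:super}
It holds that $\;|\tilde b|\,\Psi_1+|\tilde b-b|\,(R-R_1)\le\dot\Psi+(\re\tilde b)\,\Psi$.
\end{lemma}

We first finish the proof of the theorem using this lemma.

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Suppose that $|\mathcal E|\le\Psi$ at $\eta_t=s_0$, and let $I(s)=\exp\int_{s_0}^s\tilde b$. Note that $R\ge R_1$, since $a\le b$. By \eqref{eq:error} and Lemma~\ref{lem:super},
\[
 \Bigl|\frac{\mathrm d}{\mathrm ds}(I\mathcal E)\Bigr|\le|I|\bigl(\dot\Psi+(\re\tilde b)\Psi\bigr)=\frac{\mathrm d}{\mathrm ds}\bigl(|I|\,\Psi\bigr).
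\]
Integrating gives $|\mathcal E|\le\Psi$ for all $\eta_t\ge s_0$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:super}]
Put $\rho=a/b$ and $\hat\rho=N_1/N=\rho^{1-\alpha}(a^\circ/b^\circ)^\alpha$. By Lemma~\ref{lem:secant}, $\rho\le\hat\rho\le1$. Let
\[
 A=R-R_1=R(1-\rho),\qquad B=N-N_1=N(1-\hat\rho).
\]
Then $\Psi_1-\Psi=A-B$. Since $R\le N$, both $A$ and $B$ lie in $[0,N(1-\rho)]$. Hence
\[
 A+|A-B|=\max\{B,\,2A-B\}\le2N(1-\rho)-B=N(1-2\rho+\hat\rho).
\]
Let $T=|\tilde b|\Psi_1-(\re\tilde b)\Psi+|\tilde b-b|A$. We must show that $T\le\dot\Psi$. Using \eqref{eq:btilde} and $0\le\Psi_1\le N_1$, we get
\begin{align*}
 T&=(|\tilde b|-\re\tilde b)\,\Psi_1+(\re\tilde b)(A-B)+|\tilde b-b|\,A\\
 &\le\tau d\,b\,N_1+b\,(A-B)+d\,b\,\bigl(A+|A-B|\bigr)\\
 &\le bA+N\bigl[(1+d+\tau d)\,b\hat\rho-b+d\,b-2d\,a\bigr].
\end{align*}
On the other hand, $\dot R=-bA$, and the derivatives of $\log R$ and $\log R^\circ$ are $a-b$ and $a^\circ-b^\circ$. So
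\[
 \dot\Psi=bA+N\bigl[a-b+\alpha(b-b^\circ)+\alpha(a^\circ-a)\bigr].
\]
Finally, $b\hat\rho=a\,(a^\circ/a)^\alpha(b/b^\circ)^\alpha=(1+\tau)\hat a$. Thus $T\le\dot\Psi$ follows from Lemma~\ref{lem:numeric}.
\end{proof}

\section{The interpolation algorithm}

We now prove Theorem~\ref{thm:fptas}. The case $q=1$ is trivial, so let $0<\theta<1$. We use the method of Barvinok \cite{Bar16}, with the expansion over connected sets of Patel and Regts \cite{PR17}. To dispense with the degree bound, we discard connected sets that have a large boundary. All constants depend only on $q$, $w$ and $\lambda$.

\begin{lemma}\label{lem:strip}
There is $\delta\in(0,1)$ such that, for every graph, $Z_G(z)\ne0$ whenever each $z_v$ is within distance $\delta$ of $[0,\lambda]$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:stability} with $z^\circ=\one$, it is enough to cover these points by the closed disks with centre $r\in(0,1]$ and radius $r^{1-\alpha}-r$. For $r_0=3^{-1/\alpha}$ the radius is $2r_0$, so this disk contains every point within distance $r_0$ of $[0,r_0]$. For $r_0\le r\le\lambda$, the radius is bounded below by a positive constant.
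\end{proof}

Let $\beta=1/(1+w)$ and $P_G(z)=\beta^mZ_G(z)$. For $S\subseteq V$, let $e(S)$ be the number of edges inside $S$, and let $y(S)=\sum_\omega w^{|\omega|}\theta^{|\kappa(\omega)|}$, summed over the edge subsets of $G[S]$. Grouping the terms of \eqref{eq:Z} by the union $S$ of the red clusters gives
\begin{equation}\label{eq:red}
 P_G(z)=\sum_{S\subseteq V}\beta^{\,e(S)+e(S,V\setminus S)}\,y(S)\,z^S.
\end{equation}
In particular, $P_G(0)=1$. Expand $\log P_G$ as a power series at $0$. For $U\subseteq V$, let $L_k(U)$ be the sum of the coefficients of the monomials of degree $k$ whose set of variables is exactly $U$. Let $\partial U$ be the set of vertices outside $U$ that have a neighbour in $U$.

\begin{lemma}\label{lem:coef}
We have $L_k(U)=0$ unless $G[U]$ is connected and $1\le|U|\le k$. Moreover, $|L_k(U)|\le(2/\delta)^k\beta^{|\partial U|}$. The value $L_k(U)$ can be computed in time $3^{|U|}\operatorname{poly}(n,k)$.
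\end{lemma}

\begin{proof}
Let $H=G[U]$, and let $d_v$ be the number of edges from $v\in U$ to $V\setminus U$. By \eqref{eq:red}, setting $z_v=0$ outside $U$ turns $P_G$ into $P_H\bigl((\beta^{d_v}z_v)_{v\in U}\bigr)$. If $H$ is disconnected, then $P_H$ factorises, and $\log P_H$ has no monomial involving all of $U$. This gives the first claim.

Suppose that $k\ge|U|$ and $|z_v|\le\delta$ for all $v\in U$. By Lemma~\ref{lem:strip}, the polynomial $t\mapsto P_H(tz)$ has no zero with $|t|\le1$, and its degree is at most $|U|$. So the coefficient of $t^k$ in its logarithm has modulus at most $|U|/k\le1$. By Cauchy's estimate, each monomial of degree $k$ in $\log P_H$ has a coefficient of modulus at most $\delta^{-k}$. At most $2^k$ of these monomials involve all of $U$. Each of them gains a factor of at most $\prod_{v\in U}\beta^{d_v}\le\beta^{|\partial U|}$ from the rescaling. This gives the second claim.

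For the last claim, let $\sigma(S)$ be the total weight of the connected spanning subgraphs of $G[S]$. For $S\ne\emptyset$, conditioning on the cluster $S'$ of the least vertex of $S$ gives
\[
 (1+w)^{e(S)}=\sum_{S'}\sigma(S')\,(1+w)^{e(S\setminus S')},\qquad y(S)=\sum_{S'}\theta\,\sigma(S')\,y(S\setminus S').
\]
These recursions determine $\sigma(S)$ and $y(S)$ for all $S\subseteq U$. Inclusion--exclusion then gives
\[
 L_k(U)=\sum_{U'\subseteq U}(-1)^{|U\setminus U'|}\,[t^k]\log P_G(t\one_{U'}).
\]
Both steps range over pairs of nested subsets of $U$, and there are $3^{|U|}$ such pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fptas}]
By \cite[Lemma~2.2.3]{Bar16}, for any $\gamma>0$ there are $r>1$ and a real polynomial that fixes $0$ and $1$ and maps the disk $|t|\le r$ to within distance $\gamma$ of $[0,1]$. After scaling and a small perturbation, we obtain a fixed polynomial $\phi$ with rational coefficients such that $\phi(0)=0$, $\phi(1)=\lambda$, and $\phi(t)$ is within distance $\delta$ of $[0,\lambda]$ for $|t|\le r$.

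The polynomial $g(t)=P_G(\phi(t)\one)$ has degree $O(n)$ and no zero with $|t|\le r$. Hence the coefficient of $t^j$ in $\log g$ is $O(nr^{-j})$. For some $K=O(\log(n/\eps))$, the terms of degree at most $K$ therefore approximate $\log g(1)=\log P_G(\lambda\one)$ within $\eps/3$. Their sum at $t=1$ is
\begin{equation}\label{eq:taylor}
 \sum_{k=1}^K\nu_k\sum_{U}L_k(U),\qquad\text{where }\nu_k=\sum_{j\le K}[t^j]\,\phi(t)^k.
\end{equation}
Here $|\nu_k|\le M^k$, where $M$ is the sum of the absolute values of the coefficients of $\phi$.

We keep only the sets with $|\partial U|\le L$. To bound the error, consider site percolation with density $s=1-\sqrt\beta$. A connected set $U\ni v$ is the cluster of $v$ with probability $s^{|U|}\beta^{|\partial U|/2}$, and these probabilities sum to at most $1$. Thus
\[
 \sum_{\substack{U\text{ connected}\\|U|\le k,\ |\partial U|>L}}\beta^{|\partial U|}\le n\,s^{-k}\beta^{L/2}.
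\]
By Lemma~\ref{lem:coef}, the discarded terms of \eqref{eq:taylor} contribute at most $n\beta^{L/2}\sum_{k\le K}(2M/(\delta s))^k$ in absolute value. This is at most $\eps/3$ for some $L=O(\log(n/\eps))$.

To list the remaining sets, start from a vertex. Repeatedly take the first undecided neighbour of the current set, and place it either in $U$ or in $\partial U$. The search tree has depth at most $K+L$, so it produces at most $n2^{K+L}$ sets, from which we remove duplicates. By Lemma~\ref{lem:coef}, the truncated sum can be computed in time $(n/\eps)^{O(1)}$. We output a rational approximation, within a factor $e^{\pm\eps/3}$, of its exponential multiplied by $\beta^{-m}$.
\end{proof}

\section{Missing proofs}

\subsection{The second-order estimate}\label{sec:numeric}

\begin{proof}[Proof of Lemma~\ref{lem:numeric}]
Put $x=b-b^\circ$ and $y=a^\circ-a$. Then $0\le x\le\theta y$ and $x\le b^\circ$. By Bernoulli's inequality,
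\[
 0\le\tau\le\frac{\alpha x}{b^\circ}\le\alpha\le\frac1{15},\qquad\text{and}\qquad\tau\le\frac{\alpha y}{b^\circ}.
\]
Let $\mu=(1+\tau)(1+d+\tau d)=(1+\tau)(1+\tau^2)/(1-\tau)$. Since $\tau\le1/15$,
\[
 d\le1.1\,\tau,\qquad\mu-1\le2.3\,\tau,\qquad\mu-1-2d=\frac{\tau^2(1+\tau)}{1-\tau}\le1.2\,\tau^2.
\]
The left side of the desired inequality equals
\begin{equation}\label{eq:four}
 (\hat a-a)+(\mu-1)(\hat a-a)+(\mu-1-2d)\,a+d\,b.
\end{equation}
We bound the four terms in turn.

For $s\ge a$, concavity gives $(a/s)^{1-\alpha}\le1-(1-\alpha)(s-a)/s$. Since $a^\circ\le b^\circ$,
\[
 \hat a-a=\alpha\int_a^{a^\circ}(a/s)^{1-\alpha}\,\mathrm ds\le\alpha y-\alpha(1-\alpha)\frac{y^2}{2b^\circ}.
\]
Using $\hat a-a\le\alpha y$ and $a\le b^\circ$, the second and third terms are at most $2.3\,\alpha^2y^2/b^\circ$ and $1.2\,\alpha^2y^2/b^\circ$, respectively. For the last term,
\[
 \tau b=\alpha\int_{b^\circ}^b\frac bs\Bigl(\frac s{b^\circ}\Bigr)^\alpha\mathrm ds\le\alpha(1+\tau)\Bigl(x+\frac{x^2}{2b^\circ}\Bigr).
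\]
Now $(1+\tau)/(1-\tau)=1+2d$ and $x+x^2/(2b^\circ)\le3x/2$. Hence
\[
 d\,b\le\alpha x+\frac{\alpha x^2}{2b^\circ}+3\alpha d\,x\le\alpha x+\frac{\alpha\theta^2y^2}{2b^\circ}+3.3\,\frac{\alpha^2y^2}{b^\circ}.
\]
Altogether, \eqref{eq:four} is at most
\[
 \alpha(x+y)-\frac{\alpha y^2}{2b^\circ}\bigl(1-\theta^2-14.6\,\alpha\bigr).
\]
The bracket is positive, because $15\alpha=1-\theta^2$.
\end{proof}

\subsection{Zeros for $q>2$}\label{sec:converse}

We use Montel's theorem on a tree recursion, a method employed for the independence polynomial in \cite{PR19}.

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $z=e^{-\zeta}$. Write $Z_{T_k}=B_k+\theta A_k$ according to the colour of the cluster of the top vertex. Then $B_0=1$, $A_0=z$, and
\[
 B_{k+1}=\bigl((1+w)B_k+\theta A_k\bigr)^3,\qquad A_{k+1}=z\bigl(B_k+(\theta+w)A_k\bigr)^3.
\]
For real $\zeta=h>0$, the numbers $H_k=\log(B_k/A_k)$ satisfy $H_0=h$ and $H_{k+1}=h+3\varphi(H_k)$, where
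\[
 \varphi(H)=\log\frac{1+w+\theta e^{-H}}{1+(\theta+w)e^{-H}}.
\]
On $[0,\infty)$ the function $\varphi$ is increasing and bounded, with $\varphi(0)=0$. So $H_k$ increases to the least non-negative solution $H(h)$ of $\Gamma(H)=h$, where $\Gamma(H)=H-3\varphi(H)$. A direct calculation gives
\[
 \varphi'(0)=\frac w{q+w},\qquad\varphi''(0)=\frac{w(q-2)}{(q+w)^2}>0.
\]
At $w=q/2$ we have $\Gamma'(0)=0$ and $\Gamma''(0)<0$. Thus there is $\bar H>0$ such that, for all $w$ close to $q/2$, the function $\Gamma$ is strictly concave on $[0,\bar H]$ and $\Gamma'(\bar H)<0$.

Take $w$ slightly below $q/2$, so that $\Gamma'(0)$ is positive and small. The maximum $h_*$ of $\Gamma$ on $[0,\bar H]$ is attained at some $H_*\in(0,\bar H)$, and $0<h_*\le\Gamma'(0)\bar H<\eps$. We have $H(h)\le H_*$ for $h\le h_*$, while $H(h)>\bar H$ for $h>h_*$. So $H(h)$ is discontinuous at $h_*$.

Suppose that $Z_{T_{k+1}}$ has no zero in some open disk around $h_*$, for infinitely many $k$. For these $k$, the meromorphic function
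\[
 u_k(\zeta)=\theta^{1/3}e^{-\zeta/3}\,\frac{B_k+(\theta+w)A_k}{(1+w)B_k+\theta A_k}
\]
omits the three cube roots of $-1$ on that disk. By Montel's theorem, a subsequence converges locally uniformly in the spherical metric, and its limit is continuous. But on the positive real axis, $u_k^3=\theta e^{-H_{k+1}}$ converges to $\theta e^{-H(h)}$, which is discontinuous at $h_*$. This is a contradiction.
\end{proof}

\subsection{Analyticity of the free energy}\label{sec:analytic}

\begin{proof}[Proof of Corollary~\ref{cor:analytic}]
By Theorem~\ref{thm:sector}, or by the Lee--Yang theorem if $q=2$, there is an open sector around the positive axis on which no $Z_{G_i}(e^{-\zeta}\one)$ vanishes. On this sector, let $f_i$ be the holomorphic branch of
\[
 \frac1{|V(G_i)|}\log\frac{Z_{G_i}(e^{-\zeta}\one)}{Z_{G_i}(0)}
\]
that is real on the positive axis. By \eqref{eq:Z}, we have $\re f_i\le\log q$ on the sector and $0\le f_i(1)\le\log q$. So the family $(f_i)$ is locally bounded, by the Borel--Carath\'eodory inequality. It converges on the positive axis, and Vitali's theorem shows that it converges to a holomorphic function on the whole sector.
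\end{proof}

\end{document}
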